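\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Slow Chern-Simons vortices]{\bf Slow vortices of the Maxwell-Chern-Simons-Higgs system move like hard discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the law of motion of $n$ slow vortices in the self-dual Maxwell-Chern-Simons-Higgs system, for every Chern-Simons constant $\kappa>0$. As their speed $\eps$ tends to zero, the vortices move like elastic hard discs whose diameter is a constant multiple of $\log(1/\eps)$. This description holds for all times and through any number of collisions. In particular two slow vortices which approach each other head-on are reflected before they meet.
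\end{abstract}
\maketitle

\section{Introduction and main results}
\noindent Lee, Lee and Min \cite{LLM} introduced the self-dual Maxwell-Chern-Simons-Higgs model on $\R^{1+2}$ with the metric $\operatorname{diag}(1,-1,-1)$. After a rescaling its only parameter is the Chern-Simons constant $\kappa>0$, and the Lagrangian reads
\begin{gather*}
\mathcal L=-\tfrac14F^{\mu\nu}F_{\mu\nu}+\tfrac\kappa4\epsilon^{\mu\nu\rho}F_{\mu\nu}A_\rho+\tfrac12D_\mu\phi\,\overline{D^\mu\phi}+\tfrac12\partial_\mu N\partial^\mu N-U,\\
U=\tfrac12W^2+\tfrac12N^2|\phi|^2,\qquad W=S+\kappa N,\qquad S=\tfrac12(|\phi|^2-1).
\end{gather*}
The field $\phi$ is complex, $N$ and $A_\mu$ are real, $D_\mu=\partial_\mu-iA_\mu$ and $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu$. We put $E_k=F_{0k}$, $B=F_{12}$ and $J_\mu=\Im(\bar\phi D_\mu\phi)$. Vectors in the plane are identified with complex numbers, so that $A=A_1+iA_2$, and likewise $E$, $J$ and $x$. We write
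$$\partial=\partial_1-i\partial_2,\quad \db=\partial_1+i\partial_2,\quad \partial_A=D_1-iD_2,\quad \db_A=D_1+iD_2,$$
and $\Delta_A=D_1^2+D_2^2$, $L=-\Delta+|\phi|^2$. The field equations are
\begin{align}
&\Div E+\kappa B=J_0,\label{gauss}\\
&\partial_tE=i\db B+i\kappa E+J,\label{amp}\\
&D_0^2\phi=\Delta_A\phi-(W+N^2)\phi,\label{higgs}\\
&\partial_t^2N=\Delta N-\kappa W-|\phi|^2N.\label{neutral}
\end{align}
They are invariant under gauge transformations and proper Lorentz transformations. The energy-momentum tensor is symmetric and conserved, and it satisfies the dominant energy condition. Its components are
\begin{align}
&T^{00}=e=\tfrac12\big(|E|^2+B^2+|D_0\phi|^2+|D\phi|^2+|\partial_tN|^2+|\nabla N|^2\big)+U,\nonumber\\
&T^{0k}=p_k=-\Re(\overline{D_0\phi}D_k\phi)-\partial_tN\partial_kN-\textstyle\sum_lE_lF_{kl},\nonumber\\
&T^{11}+T^{22}=|D_0\phi|^2+|\partial_tN|^2+B^2-2U,\label{trace}\\
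&T^{11}-T^{22}+2iT^{12}=\overline{\partial_A\phi}\;\db_A\phi+(\db N)^2-E^2.\label{tracefree}
\end{align}

We work with the topological boundary condition $(|\phi|,N)\to(1,0)$ as $|x|\to\infty$. If $\phi$ has winding number $n>0$ at infinity, the energy is at least $\pi n$. Equality holds for the static solutions with $A_0=-N$ and
\begin{equation}\label{bog}
\mathcal B(\psi):=(B+W,\ \db_A\phi,\ LN-\kappa B)=0,\qquad \psi=(A,\phi,N).
\end{equation}
The zeros of $\phi$ are the positions of the vortices. We use the following fact, where existence is due to Chae and Kim \cite{CK} and symmetry to Han \cite{H}: \emph{for every $\kappa>0$ there is a smooth solution $\psi_*$ of \eqref{bog} such that $\phi_*$ has a single, simple zero at the origin, $|\phi_*|$ and $N_*$ are radial, and $(|\phi_*|,N_*)\to(1,0)$ at infinity.} We shall see that $1-|\phi_*|\sim c_*K_0(m|x|)$ with $c_*>0$, where $K_0$ is the modified Bessel function and
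$$m=\sqrt{1+\kappa^2/4}-\kappa/2\in(0,1).$$

Global existence for the Cauchy problem was proved by Chae and Chae \cite{CC} and, in the energy space, by Yuan \cite{Y}. Pecher \cite{P} obtained local solutions for rougher data and unconditional uniqueness. These results leave open how the vortices move, which is our subject.

For the abelian Higgs model ($\kappa=0$, $N=0$), slow vortices follow geodesics of the manifold of static solutions, in agreement with a principle of Manton \cite{M}. This was proved by Stuart \cite{St} and Palvelev \cite{Pa}; see also \cite{GS,GJ}, and \cite{L} for the asymptotic stability of one vortex under equivariant perturbations. In a head-on collision two such vortices merge and then leave at a right angle. Demoulini and Stuart \cite{DS} treated a nonrelativistic Chern-Simons model. For relativistic Chern-Simons vortices we know only of formal results. Kim and Min \cite{KM} and Kim and Lee \cite{KL} found velocity dependent forces. For small $\kappa$, two different magnetic flows on the moduli space were proposed in \cite{KL} and by Collie and Tong \cite{CT}; see also \cite{Ga}. Alqahtani and Speight \cite{AS} asked for a rigorous derivation in the regime of small $\kappa$, and for a point vortex description of well separated Chern-Simons vortices like the formal one of \cite{MS} for $\kappa=0$.

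We prove such a description for every fixed $\kappa>0$ and deduce the motion for all times. It is not a perturbation of geodesic motion.

By a \emph{regular hard disc motion} we mean a trajectory $Y_1(s),\dots,Y_n(s)$, $s\in\R$, of the centres of $n\ge2$ elastic discs of diameter $1$ and equal mass, with the following properties. There are finitely many contact times and $0$ is not one of them. At each of them exactly one pair touches, with nonzero normal relative velocity. The final velocities $w_j^+=Y_j'(+\infty)$ are distinct, and so are the initial velocities $w_j^-=Y_j'(-\infty)$.

For $Z=(z_1,\dots,z_n)$ let $\psi^{(j)}$ be $\psi_*(\cdot-z_j)$, in any smooth gauge, and put
$$\psi_Z^\circ=\Big(\sum A^{(j)},\ \prod\phi^{(j)},\ \sum N^{(j)}\Big),\qquad r(Z)=\min_{j\ne l}|z_j-z_l|.$$
Sobolev norms of perturbations of $\phi$ are taken with the covariant derivative of the background. We fix a regular hard disc motion and $\mu_0>0$, and we set
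$$\ell=m^{-1}\log(1/\eps).$$
We consider a family of smooth initial data, indexed by $\eps\to0$, which satisfy \eqref{gauss} and the following conditions.
\begin{itemize}
\item[(D1)] $|\phi|=1$ and $e=0$ for $|x|\ge1/\eps$.
\item[(D2)] $\|\psi-\psi^\circ_{Z^0}\|_{H^1}\le\eps^{\mu_0}$ for some $Z^0$ with $z_j^0/\ell\to Y_j(0)$.
\item[(D3)] For each $j$, the integral of $p$ over $|x-z_j^0|\le r(Z^0)/2$ differs from $\pi\eps Y_j'(0)$ by at most $\eps^{1+\mu_0}$, and
$$\int e\,dx\le\pi n+\frac\pi2\eps^2\sum_j|Y_j'(0)|^2+\eps^{2+\mu_0}.$$
\end{itemize}
So we start with $n$ vortices of mass $\pi$ and velocities $\eps Y_j'(0)$, and with radiation whose energy is small compared with their kinetic energy. No symmetry is assumed, and no bounds for higher derivatives. Such data exist and give global smooth solutions; see the remarks below.

Our first result is the law of motion.

\begin{theorem}\label{T1}
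Let $\kappa>0$ and $\beta=2c_*^2m(1+m^2)$. There is $\gamma>0$ such that the following holds for small $\eps$ and $0\le t\le\eps^{-1-\gamma}$. After a gauge transformation, $\psi(t)$ is at distance $O(\eps)$ in $H^1$ from a solution of \eqref{bog} with zeros $z_1(t),\dots,z_n(t)$, and there are $C^1$ functions $V_j$ with
\begin{align*}
\dot z_j&=V_j+O(\eps^{1+\gamma}),\\
\dot V_j&=-i\beta\sum_{l\ne j}K_0(m|z_j-z_l|)\,(V_j-V_l)+O(\eps^{2+2\gamma}).
\end{align*}
\end{theorem}

It is proved in section 2. The force does no work, but at distance about $\ell$ it turns the relative velocity like a magnetic mirror. This leads to the main theorem, which is proved with its corollary in section 4.

\begin{theorem}\label{T2}
Let $\kappa>0$. For small $\eps$ and all $t\in\R$, after a gauge transformation, $\psi(t)$ is at distance $O(\eps)$ in $H^1$ from a solution of \eqref{bog} with zeros $z_j(t)$, and
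$$\lim_{\eps\to0}\ \sup_{t\in\R}\frac{|z_j(t)-\ell\,Y_j(\eps t/\ell)|}{\ell+\eps|t|}=0.$$
Moreover $\eps^{-1}\dot z_j(t)-Y_j'(\eps t/\ell)\to0$, uniformly for $\eps t/\ell$ outside any fixed neighbourhood of the contact times. For each small $\eps$ the asymptotic velocities $\lim_{t\to\pm\infty}z_j(t)/t$ exist, and they equal $\eps(w_j^\pm+o(1))$.
\end{theorem}

\begin{Cor}\label{C1}
Let $n=2$ and let $b\ge0$ be the impact parameter of the two discs. As $\eps\to0$, the angle between the relative velocities of the vortices at $t=-\infty$ and $t=+\infty$ tends to $2\arccos b$ if $b<1$, and to $0$ if $b>1$. If $b<1$, their least distance is $(1+o(1))\ell$. In particular the scattering angle of a head-on collision tends to $\pi$, for every $\kappa>0$.
\end{Cor}

\noindent{\bf Remarks:} 1. Global existence for our data follows from \cite{CC,Y} and finite speed of propagation in Lorenz gauge. Indeed, outside any given disc one can cut off the data to the nontopological vacuum $\phi=0$, $N=1/(2\kappa)$, $A=0$. One then adjusts $D_0\phi$ there so that the error in \eqref{gauss} has integral zero, and removes this error by a compactly supported change of $E$ outside the disc.

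2. To obtain data with (D1)--(D3) for small $\mu_0$, superpose $n$ Lorentz boosted vortices in the same way as in $\psi_Z^\circ$. The error in \eqref{gauss} is $O(\eps^{1+c})$. It is removed by adding $(\nabla f,if\phi)$ to $(E,D_0\phi)$, where $Lf$ is that error. Then cut off the exponentially small tails at $|x|\sim1/\eps$ and restore \eqref{gauss} there by changing $J_0$. Condition (D3) follows from \eqref{eid} and \eqref{pid} below.

3. The constants depend on $\kappa$, so the joint limit $\kappa\sim\eps\to0$ of \cite{KL,CT} is not covered. We do not claim that the radiation near the vortices decays.

\medskip
The passage to infinite time rests on the next estimate. It says that radiation of small energy has almost nonnegative mean pressure, with constants independent of the scale $R$. It is proved in section 3.

\begin{theorem}\label{T3}
For every $\kappa>0$ there are $\vartheta,C>0$ with the following property. Let $R\ge1$, and consider a smooth solution on $Q=\{|t|\le3R,\ |x|\le10R\}$ with $\fe:=R^{-1}\iint_Qe\le\vartheta$. Then the mean of $|\phi(0,\cdot)|$ over the unit disc is different from $\frac12$. If it is larger than $\frac12$, then
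$$\iint\eta^2\,G_{kl}T^{kl}\,dx\,dt\ge-C\fe$$
for all constant symmetric matrices $G$ with $|G-I|\le\vartheta$ and all real $\eta\in C_0^\infty(\{|t|,|x|<R\})$ with $|\eta|\le1$ and $|\nabla_{t,x}\eta|\le1/R$.
\end{theorem}

Several ideas in the proofs come from elsewhere. The Dirac system of section 2 is the classical counterpart of the supersymmetry of the model \cite{LLM2}, and our gauge condition is that of \cite{St}. Localized conservation laws are used as in \cite{MMT} and in the work \cite{Mo} on slow kinks. Sections 3 and 4 combine a normal form \cite{Sh}, a monotonicity formula of Morawetz type (compare \cite{N,Gr}) and the hole filling device \cite{W}.

We write $\langle X,X'\rangle=\int\bar X\cdot X'dx$ and $\|\cdot\|$ for the $L^2(\R^2)$ norm. Constants $c,C>0$ and implicit constants may depend on $\kappa$, $Y$ and $\mu_0$. Unless stated otherwise, $o(\cdot)$ refers to $\eps\to0$ and is uniform in time.

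\section{Proof of Theorem \ref{T1}}
We begin by writing the field equations as a linear Dirac system. Put
\begin{align*}
\Psi&=\big(E-\db N,\ D_0\phi-iN\phi,\ B+W+i\partial_tN,\ \db_A\phi\big),\\
\Theta&=\tfrac12\big(i(B-W)-\partial_tN,\ \partial_A\phi,\ i(\bar E+\partial N),\ D_0\phi+iN\phi\big).
\end{align*}
For $X=(X^1,\dots,X^4)$ define the skew-adjoint operator
$$\cH X=\begin{pmatrix}i\db X^3-i\bar\phi X^4+i\kappa X^1\\ \partial_AX^4-\phi X^3-2iNX^2\\ -i\partial X^1+\bar\phi X^2-i\kappa X^3\\ \db_AX^2-i\phi X^1\end{pmatrix}.$$
Let $\nabla_t$ act as $\partial_t$ on $X^1,X^3$ and as $D_0-iN$ on $X^2,X^4$. For a real cutoff $\chi$ put
$$\cJ_\chi(\Theta,\Psi)=-\int\db\chi\,\big(i\overline{\Theta^1}\Psi^3+\overline{\Theta^4}\Psi^2\big)+\partial\chi\,\big(\overline{\Theta^2}\Psi^4-i\overline{\Theta^3}\Psi^1\big)\,dx.$$

\begin{lemma}\label{L1}
Every smooth solution satisfies $\nabla_t\Psi=\cH\Psi$, $\nabla_t\Theta=\cH\Theta$ and
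\begin{align}
e&=\tfrac12|\Psi|^2+\tfrac12(B+\curl J)+\Div(NE),\label{eid}\\
p&=-\bar\Theta\cdot\Psi-i\db\big(NS+\tfrac\kappa2N^2\big),\label{pid}\\
\mathcal B(\psi)&=\big(\Re\Psi^3,\ \Psi^4,\ \Div\Psi^1-\Im(\bar\phi\Psi^2)\big),\label{bid}\\
\tfrac{d}{dt}\langle\chi\Theta,\Psi\rangle&=\cJ_\chi(\Theta,\Psi)+\langle(\partial_t\chi)\Theta,\Psi\rangle.\label{flux}
\end{align}
Formula \eqref{flux} also holds with $\Theta$ in place of $\Psi$.
\end{lemma}

\begin{proof}
We use $\partial_tB=\curl E$, $[D_0,D_k]=-iE_k$, $\bar\phi D_\mu\phi=\partial_\mu S+iJ_\mu$ and
$$\partial E=\Div E+i\curl E,\qquad\partial_A\db_A=\Delta_A+B,\qquad\db_A\partial_A=\Delta_A-B.$$
With these, row 1 for $\Psi$ and row 3 for $\Theta$ reduce to \eqref{amp}. Row 2 for $\Psi$ and row 4 for $\Theta$ reduce to \eqref{higgs}. Row 3 for $\Psi$ and row 1 for $\Theta$ follow from \eqref{gauss} and \eqref{neutral}. The remaining two rows are the commutator identity.

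Expanding the squares and using $\curl J=2\Im(\overline{D_1\phi}D_2\phi)-B|\phi|^2$ gives
$$\tfrac12|\Psi|^2=e-E\cdot\nabla N-N(J_0-\kappa B)-\tfrac12(B+\curl J).$$
This is \eqref{eid} by \eqref{gauss}, which also gives \eqref{bid}. In the same way $\bar\Theta\cdot\Psi=-p-iW\db N-iN\db S$, which is \eqref{pid}. In $\partial_t(\bar\Theta\cdot\Psi)$ the terms of order zero cancel, and \eqref{flux} follows.
\end{proof}

For our solutions $e=0$ and $|\phi|=1$ when $|x|\ge|t|+1/\eps$, and $\int B=2\pi n$. Hence
\begin{equation}\label{cons}
\|\Psi(t)\|^2=2\int e\,dx-2\pi n\le\pi\eps^2\sum|Y_j'(0)|^2+2\eps^{2+\mu_0},
\end{equation}
and this quantity is constant. For a static solution \eqref{bog} we have
$$\Psi=0,\qquad\Theta=(iB,\ D_1\phi,\ i\partial N,\ iN\phi),\qquad\cH\Theta=0,\qquad|\Theta|^2=e.$$

\subsection*{Static solutions}
Since $\kappa=1/m-m$, the matrix
$$\mathbb M=\begin{pmatrix}1&\kappa\\ \kappa&1+\kappa^2\end{pmatrix}$$
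has the eigenvectors $(-1,m)$ and $(m,1)$, with eigenvalues $m^2$ and $m^{-2}$. Fix $m'$ with $m<m'<\min(2m,1/m)$.

For real $\rho,\nu$ the substitution
\begin{equation}\label{cg}
(A,\phi,N)\mapsto(A-i\db\rho,\ e^\rho\phi,\ N+\nu)
\end{equation}
preserves the equation $\db_A\phi=0$. The other equations in \eqref{bog} can be written as $B+W=0$ and $LN+\kappa W=0$. Their linearization with respect to $(\rho,\nu)$ is
$$\mathcal S(\rho,\nu)=\big(L\rho+\kappa\nu,\ (L+\kappa^2)\nu+(\kappa+2N)|\phi|^2\rho\big).$$

\begin{lemma}\label{L2}
Let $\psi=\psi_*$ and $\sigma=\log|\phi|$. Then $N$, $B$ and $x\cdot\nabla\sigma$ are positive. There is $c_*>0$ such that for $|x|\ge1$
\begin{equation}\label{tail}
(\sigma,N,B)=c_*K_0(m|x|)\,(-1,m,m^2)+O(e^{-m'|x|}),
\end{equation}
and this relation may be differentiated. The operator $\mathcal S$ is injective on $H^2\times H^2$.
\end{lemma}

\begin{proof}
We have $\Delta\sigma=W$ for $x\ne0$, and $\Delta N=\kappa W+|\phi|^2N$. Suppose that $S$ has a positive maximum. Then $W\le0$ at that point, so $N$ has a negative minimum, and $W\le0$ holds also at the minimum point. There $\Delta N\ge0$ forces $W=0$ and $\phi=0$, which is incompatible with $N<0$. Thus $S\le0$. The maximum principle and the equations
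$$(L+\kappa^2)N=-\kappa S,\qquad(L+\kappa^2)B=|D\phi|^2+\kappa N|\phi|^2$$
now give $N>0$ and $B>0$.

For $|x|\ge1$ we have $(\Delta-\mathbb M)(\sigma,N)=O(\sigma^2+N^2)$. The positive function $y=mN-\sigma$ dominates $|\sigma|$ and $N$ up to a constant, so $\Delta y=(m^2+O(y))y$. By comparison $y\lesssim e^{-m''|x|}$ for each $m''<m$. Hence $y$ is a positive decaying solution of an exponentially small perturbation of the modified Bessel equation, and $y=cK_0(m|x|)(1+O(e^{-m''|x|}))$ with $c>0$. Next, $(\Delta-m^{-2})(m\sigma+N)=O(y^2)$ gives $m\sigma+N=O(e^{-m'|x|})$. With interior elliptic estimates this proves \eqref{tail}. It follows that
$$\rho_0:=x\cdot\nabla\sigma=\int_{|x|}^\infty B(r)\,r\,dr>0.$$

Applying $x\cdot\nabla$ to the equations for $\sigma$ and $N$ we find
$$\mathcal S(\rho_0,x\cdot\nabla N)=(2B,\ 2\kappa B-2|\phi|^2N).$$
Put $w=\kappa(\kappa+2N)|\phi|^2\ge0$. Elimination of $x\cdot\nabla N$ gives
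$$(L+\kappa^2)L\rho_0-w\rho_0=2LB+2\kappa|\phi|^2N.$$
The operator $\mathcal K=(L+\kappa^2)^{-1}L^{-1}$ is symmetric and has a positive kernel. Therefore
$$g:=\rho_0-\mathcal K(w\rho_0)=2(L+\kappa^2)^{-1}B+2\kappa\mathcal K(|\phi|^2N)>0.$$
If $\mathcal S(\rho,\nu)=0$, then $\rho=\mathcal K(w\rho)$, and so
$$\int w\rho_0|\rho|\le\int w\rho_0\,\mathcal K(w|\rho|)=\int(\rho_0-g)\,w|\rho|.$$
Hence $\rho=0$ and $\nu=0$.
\end{proof}

Now let $r=r(Z)$ be large. We put
$$d(x)=\min_j|x-z_j|,\qquad\delta=\frac{m'-m}{32m}<\frac1{32},\qquad\omega=e^{-(1-\delta)mr}.$$
Let $\Theta_j$ be the vector $\Theta$ of the single vortex $\psi^{(j)}$, with its second and fourth components multiplied by $\prod_{l\ne j}\phi^{(l)}$. Fix a nonzero, radially nonincreasing $\zeta\in C_0^\infty(\R^2)$. For a perturbation $u=(a,\varphi,\nu)$ of a background $\psi$ define
$$\mathcal Gu=-\Div a+\Im(\bar\phi\varphi),\qquad\Lambda_ju=\int\nabla\zeta(x-z_j)\Re(\bar\phi\varphi)\,dx.$$
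We denote the linearization of $\mathcal B$ by $\mathcal B'$. A subscript $Z$ refers to the background $\psi_Z$ of the next lemma.

\begin{lemma}\label{L3}
For large $r$ there is a solution $\psi_Z$ of \eqref{bog} which arises from $\psi_Z^\circ$ by \eqref{cg}, where $(\rho,\nu)$ is smooth in $Z$ and $\|(\rho,\nu)\|_{H^4}+\|\nabla_Z(\rho,\nu)\|_{H^4}\lesssim\omega$. It satisfies
\begin{gather}
\Big\|\Theta_Z-\sum\Theta_l\Big\|+\|\cH_Z\Theta_j\|+|\langle\Theta_j,\Theta_l\rangle-\pi\delta_{jl}|\lesssim\omega,\label{approx}\\
\|u\|_{H^1}\lesssim\|\mathcal B'_Zu\|_{L^2\times L^2\times H^{-1}}+\|\mathcal G_Zu\|+\sum|\Lambda_ju|,\label{coer1}\\
\|X\|_{H^1}\lesssim\|\cH_ZX\|+\sum|\langle\Theta_j,X\rangle|.\label{coer2}
\end{gather}
\end{lemma}

\begin{proof}
We first determine the kernels for $\psi_*$. Let $u\in H^1$, $\mathcal B'u=0$ and $\mathcal Gu\in C^\infty$, so that $u$ is smooth. Assume first that $\varphi(0)=0$. Then $\varphi/\phi=\rho+if$ is bounded near $0$ and satisfies $\db(\varphi/\phi)=ia$. So it is smooth and $a=-i\db\rho+\db f$. The other two equations become $\mathcal S(\rho,\nu)=0$, and Lemma \ref{L2} gives
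\begin{equation}\label{puregauge}
u=(\db f,\ if\phi,\ 0)\quad\text{with $f$ real.}
\end{equation}
The covariant translation by $v\in\mathbb C$ is $(ivB,vD_1\phi,v\cdot\nabla N)$, and $D_1\phi(0)\ne0$. In general, therefore, $u$ is the sum of such a translation and of \eqref{puregauge}. Since $|\phi|$ is strictly increasing, $\Lambda u=0$ implies $v=0$. Then $\mathcal Gu=0$ means $Lf=0$, so $u=0$.

Now let $\cH X=0$. Apply $-i\partial$ to row 1 and add $\bar\phi$ times row 2. This gives
$$LX^3=\kappa\partial X^1-2iN\bar\phi X^2.$$
The imaginary part of this equation, the real part of row 3, and row 4 together say that $\mathcal B'(X^1,X^2,\Im X^3)=0$. After subtracting a multiple of $\Theta$ we have $X^2(0)=0$. Applying \eqref{puregauge} to both $X$ and $iX$ we get $X^2=X^3=0$. Rows 4 and 1 then give $X=0$.

For the vacuum $(0,1,0)$ we have $\mathcal S=-\Delta+\mathbb M$. The same computations show that the elliptic constant coefficient systems $(\mathcal B',\mathcal G)$ and $\cH$ have no plane wave solutions. By the Fourier transform, \eqref{coer1} and \eqref{coer2} hold in the vacuum without the sums. For $\psi_*$ they therefore hold up to a compact term, and this term can be dropped by what we have just shown. In the same way $\|(\rho,\nu)\|_{H^2}\lesssim\|\mathcal S(\rho,\nu)\|$ and $L\ge c$ for both backgrounds.

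Take a partition of unity with derivatives $O(1/r)$, subordinate to the discs $|x-z_j|<r/3$ and the set $d>r/4$. On each piece $\psi_Z^\circ$ is gauge equivalent to one vortex or to the vacuum, up to errors $O(e^{-cr})$. So all four estimates hold uniformly for $\psi_Z^\circ$ and for its small perturbations. Being a relatively compact perturbation of $-\Delta+\mathbb M$, the operator $\mathcal S$ has index zero. Hence it is uniformly invertible.

The error $\mathcal B(\psi_Z^\circ)$ and its derivatives are bounded by $C\sum_{k\ne l}e^{-m|x-z_k|-m|x-z_l|}$, which is $O(\omega)$ in $L^1\cap L^\infty$. The implicit function theorem now gives $\psi_Z$. The expressions in \eqref{approx} consist of the same products of tails and of terms controlled by $(\rho,\nu)$.
\end{proof}

\subsection*{Modulation}
When $Z$ depends on $t$, we choose the gauges of the factors so that
$$\partial_t(A^{(j)},\phi^{(j)})=-\dot z_j\,(iB^{(j)},D_1\phi^{(j)}).$$
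A time derivative of $\psi_Z$, $\Theta_Z$ or $\Theta_j$ then gains a factor $|\dot Z|$ and retains the spatial decay. We decompose
$$\Psi=-\sum v_j\Theta_j+\Psi^\perp,\qquad v_j\in\mathbb C,\qquad\langle\Theta_j,\Psi^\perp\rangle=0,$$
and put
$$h=\|\Psi^\perp\|+\eps^{1+\mu},$$
where $\mu\in(0,\delta)$ is a sufficiently small constant.

\begin{lemma}\label{L4}
There are a $C^1$ curve $Z(t)$ with $Z(0)=Z^0+o(1)$ and a gauge, defined as long as $r\ge(1-\delta)\ell$, such that $u=\psi-\psi_Z$ and $g=|\Psi|+|Du|+|u|+|u|^2$ satisfy
\begin{gather}
\|g\|+\|A_0+N\|_{H^1}+|\dot Z|\lesssim\eps,\label{mod1}\\
\|g\|_{L^2(d\ge\ell/4)}+|\dot z_j-v_j|\lesssim h.\label{mod2}
\end{gather}
Moreover $v_j(0)=\eps Y_j'(0)+O(\eps^{1+2\mu})$ and $h(0)\lesssim\eps^{1+\mu}$.
\end{lemma}

We note that $\omega\le\eps^{1-2\delta}$ in this range. We also note that $E$, $B$, $D_\mu\phi$, $\partial_\mu N$, $N$, $N\phi$, $S$ and $\Theta$ differ pointwise by $O(g)$ from their values for the static solution $\psi_Z$.

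\begin{proof}
We impose the conditions
\begin{equation}\label{orth}
\int\nabla\zeta(x-z_j)\,(|\phi|^2-|\phi_Z|^2)\,dx=0,\qquad\mathcal G_Zu=0.
\end{equation}
The first is gauge invariant. Its Jacobian in $Z$ is a fixed nonzero multiple of the identity, up to $O(\|u\|_{H^1}+\omega)$. The derivative of the second with respect to the gauge function is a small perturbation of $L:H^2\to L^2$. In the gauge $A_0=-N$ the derivative $\partial_t\psi$ is smooth and compactly supported. So by (D2) and the implicit function theorem we can solve \eqref{orth} for $Z(t)$ and a gauge function in $C^1_tH^2$, as long as $\|u\|_{H^1}$ is below a fixed constant.

We have $\mathcal B'_Zu=\mathcal B(\psi)+O(|u|^2+|u|^3)$ and $\Lambda_ju=O(\|u\|^2)$. Thus \eqref{bid}, \eqref{cons} and \eqref{coer1} give $\|u\|_{H^1}\lesssim\eps+\|u\|_{H^1}^2$. So $\|g\|\lesssim\eps$ and the decomposition continues.

Differentiate the first condition in \eqref{orth} with respect to $t$. In $L^1$ of the support of $\zeta(\cdot-z_j)$ we have
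\begin{align*}
\partial_t|\phi|^2=2\Re(\bar\phi\Psi^2)&=-v_j\cdot\nabla|\phi^{(j)}|^2+O(\|\Psi^\perp\|+\eps^2+\eps\omega),\\
\partial_t|\phi_Z|^2&=-\dot z_j\cdot\nabla|\phi^{(j)}|^2+O(\omega|\dot Z|).
\end{align*}
The derivative of $\nabla\zeta$ contributes $O(\eps|\dot Z|)$. This gives $\dot z_j=v_j+O(h)$.

Put $a_0=A_0+N$. Then $\partial_t(A,\phi)=(\Psi^1+\db a_0,\Psi^2+ia_0\phi)$. Differentiating the second condition we obtain $(L_Z+\Re(\bar\phi_Z\varphi))a_0=O(\eps)$ in $H^{-1}$. This completes \eqref{mod1}.

Next apply \eqref{coer1} to $wu$, where $w=\min(1,e^{c(d-\ell/4)})$ and $c$ is small. Since $|\nabla w|\le cw$, the commutators are absorbed, and
$$\|wu\|_{H^1}\lesssim\|w\Psi\|+\eps^2+\eps e^{-c\ell/4},\qquad\|w\Psi\|\lesssim\|\Psi^\perp\|+\eps e^{-c\ell/4}.$$
This proves \eqref{mod2} if $\mu\le c/(4m)$.

At $t=0$ we have $r\ge(1+c)\ell$. So the integral of $e+N^2+S^2$ over $d\ge r/2-2$ is $O(\eps^{1+c})$, with a smaller $c$. Hence we may replace the disc in (D3) by a smooth cutoff $\chi$, and by \eqref{pid}
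$$\int\chi p\,dx=-\langle\chi\Theta,\Psi\rangle+O(\eps^{1+c})=\pi v_j+O(\eps^{1+c}).$$
This gives $v_j(0)$. The bound for $h(0)$ follows from \eqref{cons} and
\begin{equation}\label{pyth}
\|\Psi\|^2=\pi\sum|v_j|^2+\|\Psi^\perp\|^2+O(\omega\eps^2).
\end{equation}
\end{proof}

\subsection*{The force}
\begin{lemma}\label{L5}
Let $R(t)\ge\ell$ be smooth with $|\dot R|\lesssim\eps$. As long as $r\ge(1-\delta)R$, there are $C^1$ functions $V_j=v_j+O(\eps^{6/5})$ with
$$\dot V_j=-i\beta\sum_{l\ne j}K_0(m|z_j-z_l|)(V_j-V_l)+O\big(h^2/R+\eps^{2+4\delta}\big).$$
\end{lemma}

\begin{proof}
Fix $j$. Let $\chi$ be a cutoff depending on $(x-z_j)/R$, equal to $1$ for $|x-z_j|\le R/4$ and to $0$ for $|x-z_j|\ge R/3$. Its derivatives are supported in $d\ge\ell/4$. On this set $\Theta$, $\Theta_Z$ and the $\Theta_l$ are $O(\eps^{1/5})$ in $L^2$. Hence
$$\mathcal P:=-\langle\chi\Theta,\Psi\rangle=\pi v_j+O(\eps^{6/5}).$$
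By \eqref{mod2}, $\cJ_\chi(\Theta-\Theta_Z,\Psi)=O(h^2/R)$. Since $\frac15-2\delta\ge4\delta$, we get from \eqref{flux} and \eqref{approx}
\begin{equation}\label{Pdot}
\dot{\mathcal P}=\sum_{k,l}v_l\,\cJ_\chi(\Theta_k,\Theta_l)-\cJ_\chi(\Theta_Z,\Psi^\perp)+O\big(h^2/R+\eps^{2+4\delta}\big).
\end{equation}

The second term is too large to be neglected, but it is almost a time derivative. Write it as $\langle G,\Psi^\perp\rangle$. Then $\|G\|\lesssim\eps^{1/5}$ and $\|\partial_tG\|\lesssim\eps^{6/5}$. Let $\Pi$ be the orthogonal projection onto the complement of the $\Theta_l$. By \eqref{approx} and \eqref{coer2} the skew-adjoint operator $\Pi\cH_Z\Pi$ is uniformly invertible on the range of $\Pi$. Let $X=\Pi X$ solve $\Pi\cH_ZX=\Pi G$. Then $\|X\|_{H^1}\lesssim\eps^{1/5}$, and differentiation of this equation gives $\|\partial_tX\|\lesssim\eps^{6/5}$. By Lemma \ref{L1} and \eqref{mod1}, $\partial_t\Psi=\cH_Z\Psi+O(\eps^2)$ in $H^{-1}$. Therefore
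$$\langle G,\Psi^\perp\rangle=-\langle X,\cH_Z\Psi\rangle+O(\eps^{6/5}\omega)=-\frac d{dt}\langle X,\Psi\rangle+O(\eps^{2+4\delta}).$$
We define $\pi V_j=\mathcal P-\langle X,\Psi\rangle$.

It remains to compute the sum in \eqref{Pdot}. For a single static vortex $\cJ_\chi(\Theta,\Theta)=0$ by \eqref{flux}. The factors $|\phi^{(l)}|^2=1+O(e^{-m|x-z_l|})$ thus give $\cJ_\chi(\Theta_k,\Theta_k)=O(\eps^{1/4}\omega)$.

Now let $k\ne l$ and $f_k=K_0(m|x-z_k|)$. In the gauge $\phi_Z>0$ on $d\ge\ell/4$, \eqref{tail} gives
$$\Theta_k=c_*\big(im^2f_k,\ -\partial f_k,\ im\partial f_k,\ imf_k\big)+O(\eps^{8\delta}e^{-m|x-z_k|}).$$
We insert this and use $\Delta f_k=m^2f_k-2\pi\delta_{z_k}$. Up to $O(\eps^{8\delta}\omega)$ we obtain
\begin{align*}
\cJ_\chi(\Theta_k,\Theta_l)&=-ic_*^2m(1+m^2)\int\big(\db\chi\,f_k\partial f_l-\partial\chi\,f_l\db f_k\big)dx\\
&=\frac{i\beta}2\int\chi\,(f_k\Delta f_l-f_l\Delta f_k)=i\pi\beta K_0(m|z_k-z_l|)(\delta_{jk}-\delta_{jl}).
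\end{align*}
This is the claimed formula with $v$ in place of $V$ on the right. Replacing $v$ by $V$ costs $O(\omega\eps^{6/5})$.
\end{proof}

\subsection*{The collisions}
Put $\tau=\eps t$. Choose a smooth function $R_0$ with bounded derivative such that, for $s\ge0$,
$$1\le R_0(s)\le\min_{j\ne l}|Y_j(s)-Y_l(s)|,\qquad R_0(s)\gtrsim1+s.$$
This is possible because the $w_j^+$ are distinct. Let $R=\ell R_0(\tau/\ell)$. We work on the largest interval starting at $0$ on which $r\ge(1-\delta)R$ and $\tau\le\eps^{-\gamma}$.

The main term in Lemma \ref{L5} does not change $\sum|V_j|^2$. So \eqref{cons} and \eqref{pyth} give
$$h(t)^2\lesssim\eps^{2+2\mu}(1+\tau)+\int_0^t\frac{\eps\,h(t')^2}{1+\eps t'}\,dt'.$$
By Gronwall's lemma $h^2\lesssim\eps^{2+2\mu}(1+\tau)^C$. For small $\gamma$ we conclude
\begin{equation}\label{hsmall}
h\le\eps^{1+\gamma}.
\end{equation}
Thus the equations of Theorem \ref{T1} hold on our interval. We show that they imply
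\begin{equation}\label{discs}
z_j=\ell Y_j(\tau/\ell)+o(\ell+\tau),\qquad V_j=\eps Y_j'(\tau/\ell)+o(\eps),
\end{equation}
the second relation away from the contact times. The first gives $r\ge(1-o(1))R$, so that the interval extends to $\tau=\eps^{-\gamma}$.

Put $\mathfrak b(r)=2\beta K_0(mr)/\eps$ and define $r_*$ by $\mathfrak b(r_*)=1$. Then $r_*=\ell+O(\log\ell)$. Moreover $\mathfrak b(r_*+y)\le e^{-my}$ for $y\ge0$, and $\mathfrak b(r_*+y)\to e^{-my}$ locally uniformly in $y\in\R$. A pair at distance at least $(1+c)\ell$ has $\mathfrak b\lesssim\eps^c$. So between contacts the $V_j/\eps$ change by $o(1)$. The same holds after the last contact, where the distances grow linearly. By induction it suffices to pass one contact time $s_0$, say of the discs $1$ and $2$.

Fix a short interval around $s_0$ and assume \eqref{discs} at its left end. As the $V_j/\eps$ are bounded, all other pairs stay at distance at least $(1+c)\ell$ while $\tau/\ell$ is in this interval. Hence $V_1+V_2$ and $V_3,\dots,V_n$ change by $o(\eps)$. For $\xi=z_1-z_2$ and $w=(V_1-V_2)/\eps$ we have
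$$\frac{d\xi}{d\tau}=w+O(\eps^c),\qquad\frac{dw}{d\tau}=-i\mathfrak b(|\xi|)\,w+O(\eps^c).$$
Put $y=|\xi|-r_*$ and fix a large $y_0$. As long as $y\ge y_0$ and $dy/d\tau\le-c$, the total change of $w$ is $O(e^{-my_0})+o(1)$. The normal velocity of the discs is not zero, so the inequality $dy/d\tau\le-c$ persists and $y$ reaches $y_0$. At that moment $\tau/\ell$, $\xi/\ell$ and $w$ agree with the incoming values for the discs at $s_0$, up to $O(e^{-my_0})+o(1)$.

Write $w\bar\xi/|\xi|=w_1+iw_2$. Since $|\xi|\to\infty$, on bounded $\tau$-intervals after that moment $(y,w_1,w_2)$ is within $o(1)$ of a solution of
$$y'=w_1,\qquad w_1'=e^{-my}w_2,\qquad w_2'=-e^{-my}w_1.$$
This system conserves $|w|$ and $k=w_2-e^{-my}/m$. Thus $y$ moves in a Morse potential:
$$(y')^2+(k+e^{-my}/m)^2=|w|^2.$$
Here $|w|^2\ge k^2+c$ if $y_0$ is large, so there is exactly one turning point, and it is simple. Hence $y$ returns to $y_0$ after a bounded time, with $w_2$ unchanged and $w_1$ reversed. Meanwhile $\xi/\ell$ has changed by $o(1)$. On the way out $w$ again changes by $O(e^{-my_0})+o(1)$. Letting first $\eps\to0$ and then $y_0\to\infty$ we obtain the law of elastic reflection. This proves \eqref{discs} and Theorem \ref{T1}. \qed

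\section{Proof of Theorem \ref{T3}}
The notation in this section is independent of the modulation above, and constants depend only on $\kappa$.

\subsection*{A gauge on the cylinder}
Let $\mathbb D$ be the disc $|x|\le5R$. The energy inequality on cones, averaged over starting times in $[-3R,-2R]$, gives $\int_{\mathbb D}e\lesssim\fe$ for $|t|\le2R$.

Consider one such time and a unit disc $\mathbb D_1\subset\mathbb D$. Let $\fe_1$ be its energy and $\mu_1$ the mean of $|\phi|$ over it. By the diamagnetic inequality $\||\phi|-\mu_1\|_{L^4(\mathbb D_1)}\lesssim\sqrt{\fe_1}$. If $\mu_1\ge\frac14$, then $\|N\|_{L^2(\mathbb D_1)}\lesssim\sqrt{\fe_1}\,(1+\|N\|_{H^1(\mathbb D_1)})$. Since $S=W-\kappa N$, this gives
\begin{equation}\label{near}
\|N\|_{H^1(\mathbb D_1)}^2+\||\phi|-1\|^2_{H^1(\mathbb D_1)}\lesssim\fe_1.
\end{equation}
So $\mu_1\notin[\frac14,\frac34]$, which is the first assertion. Under the assumption of the theorem, continuity gives $\mu_1>\frac34$ for all these times and discs. By summation \eqref{near} holds with $\mathbb D$ and $\fe$ in place of $\mathbb D_1$ and $\fe_1$.

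All spatial norms are now taken on $\mathbb D$. The Sobolev constants are uniform in $R\ge1$. At each time let $\Phi$ solve $(1-\Delta_A)\Phi=\phi$ with the covariant Neumann condition. It minimizes $\|\Phi-\phi\|^2+\|D\Phi\|^2$, so this quantity is $O(\fe)$. The field $D\Phi$ is tangent to the boundary of the convex set $\mathbb D$. Its covariant divergence is $\Phi-\phi$ and its covariant curl is $-iB\Phi$. Integration by parts therefore gives
$$\|DD\Phi\|^2\le\|\Phi-\phi\|^2+\|B\Phi\|^2+C\int|B||D\Phi|^2.$$
We also have $\|D\Phi\|_{L^4}+\||\Phi|-1\|_{L^\infty}\lesssim\sqrt\fe+\|DD\Phi\|$. For small $\fe$ it follows that $\|DD\Phi\|+\||\Phi|-1\|_{L^\infty}\lesssim\sqrt\fe$.

Since $\Phi$ is smooth in $(t,x)$ and has no zeros, there is a smooth gauge with $\Phi>0$. In this gauge $A=-\Im(D\Phi)/\Phi$ is tangent to $\partial\mathbb D$, and $\|A\|_{H^1}+\|\phi-1\|_{H^1}\lesssim\sqrt\fe$. We make one more gauge transformation, with the small solution $f\in H^2$ of the Neumann problem $\Delta f+\Div A=\Im(e^{if}\phi)$. It exists by the contraction principle and is smooth.

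In the final gauge write
$$\phi=1+\sigma+i\theta,\qquad D_0\phi=\sigma_0+i\theta_0,\qquad u=(A,\sigma,\theta,N).$$
Then $\Div A=\theta$. The time derivative of this condition is $\Div(E+\nabla A_0)=\theta_0+(1+\sigma)A_0$, and $E+\nabla A_0$ is tangent to $\partial\mathbb D$. Testing with $A_0$ we arrive at
\begin{equation}\label{loc}
\|u\|_{H^1}+\|A_0\|_{H^1}+\|(E,\sigma_0,\theta_0,\partial_tN)\|\lesssim\sqrt\fe\qquad(|t|\le2R).
\end{equation}
Let $\mathcal R$ stand for terms of size $O(|u||\nabla u|+|u|^2+|u|^3)$. We have
$$\partial_tA=E+\db A_0,\qquad\partial_t\theta=\theta_0+(1+\sigma)A_0,\qquad\partial_t\sigma=\sigma_0-A_0\theta,$$
and the field equations become
\begin{align}
(1+\sigma-\Delta)A_0&=-\kappa B+\sigma\theta_0-\theta\sigma_0,\label{e0}\\
\partial_tE&=i\kappa E-A+\db(iB+\theta)+\mathcal R,\label{e1}\\
\partial_t\theta_0&=\Delta\theta-\theta+A_0\sigma_0+\mathcal R,\label{e2}\\
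\partial_t\sigma_0&=\Delta\sigma-\partial_\sigma U-(1+\sigma)|A|^2+\theta^2+2A\cdot\nabla\theta-A_0\theta_0,\label{e3}\\
\partial_t^2N&=\Delta N-\partial_NU.\label{e4}
\end{align}

\subsection*{Virial identities}
Put
$$\fd^2=\fe+\iint\eta^2(|\nabla u|^2+\theta_0^2).$$
We call $f$ \emph{good} if $\|\eta f\|_{L^2_{t,x}}\lesssim\fd$. We write $f\simeq g$ if $|\iint\eta^2(f-g)|\lesssim\sqrt\fe\,\fd^2+\fe$. The functions $\nabla u$, $\theta_0$, $B$ and $\theta=\Div A$ are good. The embedding $\dot W^{1,1}(\R^2)\subset L^2$ and \eqref{loc} give
\begin{equation}\label{GN}
\|\eta(|u|^2+|u|^3)\|_{L^2_{t,x}}\lesssim\sqrt\fe\,\fd.
\end{equation}
Testing \eqref{e0} with $\eta^2A_0$ shows that $A_0$ and $\nabla A_0$ are good. The following expressions are therefore $\simeq0$:
\begin{itemize}
\item[(i)] any first derivative of a function which is $O(\fe)$ in $L^\infty_tL^1_x$;
\item[(ii)] the product of a good function and $O(|u|^2+|u|^3)$;
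\item[(iii)] $A_0\theta\sigma_0$, $A_0\sigma\theta_0$ and $\sigma A_0^2$, since $\eta A_0$ and $\eta\theta$ are $O(\fd)$ in $L^2_tL^4_x$.
\end{itemize}

Multiply \eqref{e0} by $A_0$ and \eqref{e2} by $\theta$, and recall that $\det\nabla A$ is a divergence. We get
$$A_0^2+|\nabla A_0|^2\simeq-\kappa BA_0,\quad\theta^2+|\nabla\theta|^2\simeq\theta_0^2+\theta_0A_0,\quad|\nabla A|^2\simeq B^2+\theta^2.$$
For small $\fe$ this yields
\begin{equation}\label{dd}
\fd^2\lesssim\fe+\iint\eta^2\big(|\nabla\sigma|^2+|\nabla N|^2+\theta_0^2+B^2\big).
\end{equation}
Next multiply \eqref{e3} by $\sigma$ and \eqref{e4} by $N$. This gives
$$\sigma_0^2+|\partial_tN|^2\simeq|\nabla\sigma|^2+|\nabla N|^2+\sigma|A|^2+\sigma\partial_\sigma U+N\partial_NU.$$
Up to terms of type (ii), $U$ is the sum of a quadratic form in $(\sigma,N)$ with Hessian $\mathbb M$ and of
$$U_3=\tfrac12\sigma^2(\sigma+\kappa N)+\sigma N^2.$$
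By \eqref{trace} we obtain
\begin{equation}\label{tr2}
T^{11}+T^{22}\simeq|\nabla\sigma|^2+|\nabla N|^2+\theta_0^2+B^2+U_3+\sigma|A|^2.
\end{equation}

\subsection*{The cubic terms}
Write $(\sigma,N)=u_-(-1,m)+u_+(m,1)$. Let $f$ be one of $A,u_-,u_+$. Let $f_0$ be $E$ in the first case, and the corresponding coordinate of $(\sigma_0,\partial_tN)$ in the other two. By \eqref{e1}, \eqref{e3}, \eqref{e4} and the embedding $L^{4/3}\subset H^{-1}$,
\begin{equation}\label{ode}
\partial_t(\eta f)=\eta f_0+g_1,\qquad\partial_t(\eta f_0)=ik\eta f_0-M^2\eta f+g_2,
\end{equation}
where $\|g_1\|_{L^2_{t,x}}+\|g_2\|_{L^2_tH^{-1}_x}\lesssim\fd$ and $(k,M)=(\kappa,1)$, $(0,m)$, $(0,1/m)$ respectively. In the Fourier variables $(\varpi,\xi)$ dual to $(t,x)$ this gives
$$(M^2+k\varpi-\varpi^2)\,\widehat{\eta f}=\widehat g_2+i(\varpi-k)\widehat g_1.$$
The roots of the polynomial are $\{1/m,-m\}$, $\{\pm m\}$ and $\{\pm1/m\}$ in the three cases.

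Let $P_f$ be a smooth multiplier in $\varpi$, equal to $1$ near these roots and supported in a small neighbourhood of them. Put $f^\flat=P_f(1_{|t|\le2R}f)$. The last equation for $|\xi|\le1$, and the goodness of $\nabla f$ for $|\xi|\ge1$, give $\|(1-P_f)(\eta f)\|_{L^2_{t,x}}\lesssim\fd$. The commutator $[P_f,\eta]$ has norm $O(1/R)$. Hence $f-f^\flat$ is good. If $k_f$ is the kernel of $P_f$, then
$$|\eta||f^\flat|^2\lesssim|k_f|*_t(|\eta||f|^2)+R^{-1}|tk_f|*_t(1_{|t|\le2R}|f|^2).$$
So $|f^\flat|^2$ satisfies the bound \eqref{GN}.

Consequently a cubic monomial in $A,\bar A,u_\pm$ is $\simeq$ the same monomial in $A^\flat,\overline{A^\flat},u_\pm^\flat$. Suppose that no sum of three corresponding roots vanishes. Then the time frequencies of the latter product stay away from $0$, and it is of type (i). As $m<1$, this applies to $u_\pm|A|^2$, $u_\pm^3$ and $u_-u_+^2$. It also applies to $u_-^2u_+$, unless $2m^2=1$. But the coefficient of $u_-^2u_+$ in $U_3$ is
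$$(m\partial_\sigma+\partial_N)U_3(-1,m)=m\big(\tfrac12+2m^2\big)+\tfrac\kappa2-2m=\frac{(2m^2-1)^2}{2m},$$
and this vanishes in the exceptional case. Thus $U_3+\sigma|A|^2\simeq0$ for every $\kappa>0$. From \eqref{dd} and \eqref{tr2} we conclude
\begin{equation}\label{tr3}
\iint\eta^2(T^{11}+T^{22})\ge c\fd^2-C\fe.
\end{equation}

\subsection*{The trace free part}
By \eqref{amp},
$$0\simeq\partial_t\big(EA-\tfrac{i\kappa}2A^2\big)=E^2+E\db A_0+iA\db(B-\kappa A_0)+AJ.$$
Put $J^\circ=J+|\phi|^2A=\db\theta+O(|u||\nabla u|)$. Then $\overline{\partial_A\phi}\,\db_A\phi=\db\bar\phi\,\db\phi-2AJ^\circ+|\phi|^2A^2$, and \eqref{tracefree} gives
$$T^{11}-T^{22}+2iT^{12}\simeq\db\bar\phi\,\db\phi+(\db N)^2+(\theta-iB+i\kappa A_0)\db A+E\db A_0.$$
All terms but the last are products of two good functions. For the last we use \eqref{ode} with $f=A$, namely the first equation for $|\varpi|\le2\kappa+\langle\xi\rangle$ and the second otherwise. This gives
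$$|\widehat{\eta E}|\lesssim\langle\xi\rangle|\widehat{\eta A}|+|\widehat g_1|+\langle\xi\rangle^{-1}|\widehat g_2|,\qquad\langle\xi\rangle=(1+|\xi|^2)^{1/2}.$$
So $\nabla(\eta E)$ is $O(\fd)$ in $L^2_tH^{-1}_x$, while $\eta A_0$ is $O(\fd)$ in $L^2_tH^1_x$. After an integration by parts we obtain
$$\Big|\iint\eta^2(T^{11}-T^{22}+2iT^{12})\Big|\lesssim\fd^2.$$
Together with \eqref{tr3} this proves Theorem \ref{T3} for small $\vartheta$. \qed

\section{Proof of Theorem \ref{T2} and Corollary \ref{C1}}
The map $(t,x)\mapsto(-t,\bar x)$, combined with charge conjugation, preserves the equations and the form of our assumptions. So we consider positive times only and write $w_j=w_j^+$.

We shift time so that the data are given at $t=2/\eps$. Then $T^{\mu\nu}=0$ for $|x|\ge t-1/\eps$. Put
$$\tau=\eps t,\qquad q=x/t,\qquad q_j=z_j/t,\qquad\varrho=\sqrt{t^2-|x|^2},\qquad\lambda_1=\eps^{-1-\gamma}.$$
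Up to the time $\lambda_1$ the claims follow from Theorem \ref{T1} and \eqref{discs}. By \eqref{hsmall} and \eqref{discs},
\begin{equation}\label{start}
q_j=\eps w_j+o(\eps),\quad v_j=\eps w_j+o(\eps),\quad\tau h^2=o(\eps^2)\qquad\text{at }t=\lambda_1.
\end{equation}

For a function $f(q)$ consider the current $\mathsf J_f^\mu=T^{\mu\nu}\partial_\nu(tf(x/t))$. Its divergence is
\begin{equation}\label{div}
\partial_\mu\mathsf J^\mu_f=t^{-1}\nabla^2f:\Sigma,\qquad\Sigma^{kl}=T^{kl}-q^kp_l-q^lp_k+q^kq^le.
\end{equation}
If $f$ has compact support we put
\begin{equation}\label{If}
I_f(t)=\int\mathsf J_f^0\,dx=\int fe+\nabla f\cdot(p-qe)\,dx=\frac d{dt}\Big(t\int fe\,dx\Big).
\end{equation}

Fix $q_*>0$, small in terms of $\vartheta$. Let $\alpha(q)$ be smooth, equal to $1-\frac12|q|^2$ for $|q|\le q_*$ and to $\sqrt{1-|q|^2}$ for $2q_*\le|q|<1$, with $\nabla^2\alpha=-I+O(q_*^2)$ in between. We foliate the interior of the light cone by the leaves
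$$H_\lambda=\{\min(t,2\varrho)=\lambda\}.$$
They are flat for $|q|\le\sqrt3/2$ and hyperboloidal outside, and they meet the support of $T$ in compact sets. Let $\cF(\lambda)$ be the flux of $\mathsf J_\alpha$ through $H_\lambda$. Its density is comparable to $T(\mathsf n,\mathsf n)$, where $\mathsf n=(t,x)/\varrho$.

Let $10b_0=\min_{j\ne l}|w_j-w_l|$. Let $\chi_j$ be a cutoff depending on $q/\eps-w_j$, equal to $1$ for $|q-\eps w_j|\le2b_0\eps$ and to $0$ for $|q-\eps w_j|\ge3b_0\eps$. Let $\cF_{\rm ext}\ge0$ be the flux of $(1-\sum\chi_j)\mathsf J_\alpha$. We argue on an interval starting at $\lambda_1$ on which
\begin{equation}\label{boot}
|q_j(\lambda)-\eps w_j|\le b_0\eps,\qquad\cF_{\rm ext}(\lambda)\le\eps^2.
\end{equation}

There $r\gtrsim\tau\ge\eps^{-\gamma}$, so Lemma \ref{L4} applies, and $\omega$ is smaller than any power of $1/t$. Let $T_*$ be the tensor of $\psi_*$. After adding to $g$ a function of norm $O(e^{-c\tau})$ we have
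\begin{equation}\label{split}
T^{\mu\nu}=\sum_jT_*^{\mu\nu}(x-z_j)+O(e^{-md}g+g^2),\qquad\|g(t)\|\lesssim\eps.
\end{equation}
Here $e_*$ is radial with integral $\pi$. By \eqref{pid} we have $x\cdot p_*=0$ and $\int p_*=0$.

\begin{lemma}\label{L6}
Under the first condition in \eqref{boot} we have $\int\chi_jp\,dx=\pi v_j+O(\eps^2)$ and
\begin{equation}\label{expand}
\cF=\pi n+\cF_{\rm ext}+\frac12\sum_j\int\chi_j|\Psi^\perp|^2dx+\frac\pi2\sum_j|v_j-q_j|^2+o(\eps^2).
\end{equation}
Moreover $\cF(\lambda_1)=\pi n+o(\eps^2)$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{pid} and $\|\chi_j\Theta-\Theta_j\|\lesssim\eps$.

On the support of $\chi_j$ we have $\mathsf J_\alpha^0=(1+\frac12|q|^2)e-q\cdot p$. By \eqref{split},
$$\int\chi_j\big(\tfrac12|q|^2e-q\cdot p\big)dx=\tfrac\pi2|q_j|^2-\pi q_j\cdot v_j+O(\eps^3+\eps^2/\tau).$$
For $\int\chi_je$ we use \eqref{eid}. With $u=(a,\varphi,\nu)$ and the covariant derivative of $A_Z$,
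$$a+J-J_Z=\nabla\Im(\bar\phi_Z\varphi)+2\Im(\bar\varphi D\phi_Z)+\Im(\bar\varphi D\varphi)-2Sa.$$
The last three terms, and also $NE$, are $O(\eps^2)$ in $L^1$ on the support of $\nabla\chi_j$. Since $|\nabla\chi_j|\lesssim1/\tau$, we get
\begin{align*}
\int\chi_je\,dx&=\pi+\frac12\int\chi_j|\Psi|^2dx+O(\eps^2/\tau)\\
&=\pi+\frac\pi2|v_j|^2+\frac12\int\chi_j|\Psi^\perp|^2dx+O(\eps^2/\tau).
\end{align*}
This proves \eqref{expand}.

On the support of $T$ we have $\varrho^2\ge t/\eps$, hence $t/\varrho\le\eps\lambda$ on $H_\lambda$. By the dominant energy condition, the flux of $\mathsf J_\alpha$ through the curved part of $H_\lambda$ is at most $2\eps\lambda$ times the energy flux through it. The latter equals the energy in $\{t=\lambda,\ |q|\ge\sqrt3/2\}$. So \eqref{mod2} and \eqref{start} give
$$\cF_{\rm ext}(\lambda_1)\lesssim\tau(h^2+e^{-c\tau})=o(\eps^2),$$
and the last claim follows from \eqref{expand} and \eqref{start}.
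\end{proof}

The next lemma says that $\cF$ is almost nonincreasing, and that this property survives a small change of $\alpha$.

\begin{lemma}\label{L7}
Let $\lambda_1\le\lambda\le\lambda'\le2\lambda$ and $\tau=\eps\lambda$, and assume \eqref{boot} on $[\lambda,\lambda']$. Let $f\in C_0^\infty(|q|<q_*)$ satisfy $|\nabla^2f|\le\vartheta/4$ and $|\nabla^3f|\le\lambda\tau^{-1/4}$. Assume that $f$ is affine on the discs $|q-q_j(t)|\le3\eps\tau^{-1/2}$ for $t\in[\lambda,\lambda']$. Then
$$(\cF+I_f)(\lambda')\le(\cF+I_f)(\lambda)+C\eps^2\tau^{-c}.$$
\end{lemma}

\begin{proof}
Put $G_0=-\nabla^2(\alpha+f)$. By \eqref{div} we have to show
\begin{equation}\label{goal}
\iint t^{-1}G_0:\Sigma\ \ge-C\eps^2\tau^{-c},
\end{equation}
where the integral is over the slab between $H_\lambda$ and $H_{\lambda'}$. Theorem \ref{T3} does not apply at the vortices. We therefore first remove the weight there.

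\emph{Step 1: a virial inequality at a vortex.} Fix $\Gamma\in C_0^\infty(|q|<2)$ with $\Gamma=\frac12|q|^2$ for $|q|\le1$, and put $\Gamma_\rho=\rho^2\Gamma(\cdot/\rho)$. For $\tau^{1/4}\le\lambda\rho\le\tau^{1/2}$ and $|y-q_j(t)|\le\rho/10$ define
$$K(t,y)=t\int\Gamma_\rho(q-y)\,e\,dx.$$
By \eqref{split},
$$t^{-1}\nabla_yK=\pi(y-q_j)+O(\eps\rho),\qquad t^{-1}\nabla_y^2K=\pi I+O(\eps).$$
So $K(t,\cdot)$ has a unique minimum point $y(t)=y_{j,\rho}(t)$, which is interior and smooth in $t$. By \eqref{If}, $|\partial_t\nabla_yK|\lesssim1$, hence $|\dot y|\lesssim1/\lambda$. The function $k(t)=K(t,y(t))$ satisfies $k'=\partial_tK$ and
$$k''=\partial_t^2K-\nabla_y^2K(\dot y,\dot y)\le\partial_t^2K=t^{-1}\int\nabla^2\Gamma_\rho(q-y):\Sigma\,dx.$$

We estimate $k'$ by \eqref{If} and \eqref{split}. The static momentum $p_*$ contributes only an exponentially small tail, since $x\cdot p_*=0$ and $\int p_*=0$. As $|q|\lesssim\eps$, we get $|k'|\lesssim\rho^2+\eps\rho\lesssim\eps^2\tau^{-1/2}$. Integration in $t$ gives
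\begin{equation}\label{laue}
\iint t^{-1}\nabla^2\Gamma_\rho(q-y_{j,\rho}(t)):\Sigma\ \ge-C\eps^2\tau^{-1/2}.
\end{equation}

\emph{Step 2: hole filling.} Let $\rho_i=8^{-i}\tau^{1/2}/\lambda$ for $0\le i\le M$, where $M$ is maximal with $\lambda\rho_M\ge\tau^{1/4}$. Fix $c_1\in(0,1)$ with $c_1|\nabla^2\Gamma|\le\vartheta/4$. Put $a_i=c_1(1-c_1)^i$ for $i<M$ and $a_M=(1-c_1)^M$, so that $\sum a_i=1$. Define
$$G=G_0-\sum_j\sum_{i=0}^Ma_i\,\nabla^2\Gamma_{\rho_i}(q-y_{j,\rho_i}(t)).$$
By \eqref{laue} it suffices to prove \eqref{goal} for $G$. Since $G_0=I$ for $|q-q_j|\le3\rho_0$, we have
$$G=(1-c_1)^i(I-c_1\nabla^2\Gamma_{\rho_i})\quad\text{for }3\rho_{i+1}\le|q-q_j|\le3\rho_i,\ i<M.$$
For $|q-q_j|\le3\rho_M$ we have $|G|\lesssim(1-c_1)^M\lesssim\tau^{-c}$, and $G=0$ for $d\le\frac9{10}\tau^{1/4}$. On $|q|\le3q_*$ the Lipschitz constant of $G$ in $(t,x)$ is $O(\tau^{-1/4})$.

At any point, $\Sigma^{kl}$ is the value of $T$ on the covectors $dx^k-q^kdt$, which annihilate $\mathsf n$. In the rest frame of $\mathsf n$, therefore, $t^{-1}G:\Sigma$ is a combination of the spatial components of $T$ only. For $|q|\ge2q_*$ its coefficient matrix is $\varrho^{-1}I$, because $t\alpha=\varrho$. For $|q|\le2q_*$ the two covectors are orthonormal up to $O(q_*^2)$. So outside the discs $|q-q_j|\le3\rho_M$ the coefficient matrix is a positive number of size $O(1/\lambda)$ times a matrix within $\vartheta$ of $I$.

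\emph{Step 3: summation over cylinders.} Let $\mathcal U$ be the slab without the tubes $|x-z_j(t)|\le\frac14\tau^{1/4}$, $\lambda\le t\le\lambda'$. By \eqref{split} and \eqref{boot}, the integral of $T(\mathsf n,\mathsf n)$ over the part of any leaf in $\mathcal U$ is $O(\eps^2)$. Hence
\begin{equation}\label{layer}
\iint_{\mathcal U\cap\{\lambda_a\le\min(t,2\varrho)\le\lambda_b\}}T(\mathsf n,\mathsf n)\lesssim\eps^2(\lambda_b-\lambda_a).
\end{equation}
All components of $T$ in the rest frame of $\mathsf n$ are bounded by $T(\mathsf n,\mathsf n)$.

Put $R=\tau^{1/8}$. Use the Riemannian metric which at each point is Euclidean in the rest frame of $\mathsf n$. Within distance $O(R)$ of a point of the slab, and in the rest frame of that point, $\mathsf n$ varies by $O(R/\lambda)$. A maximal $R/10$-separated set of centres in the slab thus gives a partition $\sum\eta_\iota^2=1$ of the following kind. In the rest frame of its centre, a fixed multiple of $\eta_\iota$ is a cutoff as in Theorem \ref{T3}, and the corresponding cylinders $Q_\iota$ have bounded overlap.

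Centres with $d\le\frac12\tau^{1/4}$ contribute nothing. Centres at which $\min(t,2\varrho)$ is within $CR$ of $\lambda$ or $\lambda'$ contribute $O(\eps^2R/\lambda)$ in total, by \eqref{layer}. For the other centres $Q_\iota\subset\mathcal U$. On these cylinders we replace the coefficients of $T$ by their values at the centre, with total error $O(\eps^2R\tau^{-1/4})$. Those with centre in $|q-q_j|\le3\rho_M$ then contribute $O(\eps^2\tau^{-c})$.

By \eqref{layer}, the numbers $\fe_\iota$ of Theorem \ref{T3} satisfy $\fe_\iota\lesssim\eps^2$ and $\sum\fe_\iota\lesssim\eps^2\lambda/R$. To check the remaining assumption of that theorem, move the centre to infinity along its leaf, avoiding the discs $d\le\frac12\tau^{1/4}$. The mean of $|\phi|$ in Theorem \ref{T3} varies continuously and never equals $\frac12$. Far out it equals $1$. Hence it is larger than $\frac12$.

By Lorentz invariance Theorem \ref{T3} now bounds the contribution of each remaining cylinder from below by $-C\fe_\iota/\lambda$. The sum of these bounds is $O(\eps^2/R)$. This proves \eqref{goal}.
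\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{start} and the proof of Lemma \ref{L6}, \eqref{boot} holds strictly at $\lambda_1$. We apply Lemma \ref{L7} on consecutive dyadic intervals. The errors add up to $O(\eps^{2+c\gamma})$, however long the interval of validity of \eqref{boot} is. With $f=0$ and Lemma \ref{L6} we get
\begin{equation}\label{first}
\cF=\pi n+o(\eps^2),\qquad\cF_{\rm ext}=o(\eps^2),\qquad v_j-q_j=o(\eps).
\end{equation}
Next take $f=\pm c\eps\chi_j(q)(q-\eps w_j)^k$, where $k=1,2$ labels the components and $c$ is small. These functions are admissible, and so $I_f(t)=I_f(\lambda_1)+o(\eps^2)$. By \eqref{If}, \eqref{split} and Lemma \ref{L6},
$$I_f=\pm c\pi\eps\,(v_j-\eps w_j)^k+O(\eps^3).$$
Hence $v_j=\eps w_j+o(\eps)$, and $q_j=\eps w_j+o(\eps)$ by \eqref{first}. This improves both parts of \eqref{boot}, which therefore hold for all $\lambda\ge\lambda_1$.

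Now \eqref{cons} and \eqref{pyth} give $h=o(\eps)$, and \eqref{mod2} gives $\dot z_j=\eps w_j+o(\eps)$ for all $t\ge\lambda_1$. Together with \eqref{mod1} and \eqref{discs} this proves all claims except the existence of the limits.

For this we fix $\eps$ and let $t\to\infty$. The function $\cF$ is bounded below and nonincreasing up to summable errors, so it converges. Let $C_j$ be the set of limit points of $q_j(t)$. Let $f\in C_0^\infty(|q|<q_*)$ be affine in a neighbourhood of each $C_j$. Lemma \ref{L7} applies to small multiples of $\pm f$ at large times. Since $I_f$ is bounded, it converges. By \eqref{If} so does $\int fe\,dx$.

Suppose that $C_j$ has diameter $D>0$; it is small compared with $b_0\eps$. Choose $y,y'\in C_j$ with $|y-y'|=D$. Let $f$ be $(q-y)\cdot(y'-y)/D$ times a cutoff which equals $1$ for $|q-y|\le2D$ and $0$ for $|q-y|\ge3D$. By \eqref{split},
$$\limsup_{t\to\infty}\Big|\int fe\,dx-\pi f(q_j)\Big|\lesssim\eps D.$$
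Since both $0$ and $D$ are limit points of $f(q_j)$, we obtain $D\lesssim\eps D$. This is false for small $\eps$. So $z_j(t)/t$ converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Two discs of diameter $1$ do not touch if $b>1$. If $b<1$, they collide once and their relative velocity is turned by the angle $2\arccos b$. The claims now follow from Theorem \ref{T2}.
\end{proof}

\end{document}
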